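\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage{geometry}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\I}{\mathcal{I}}

\title[One-dimensional Gibbs states of Ising ferromagnets]{Ordering and uniqueness of one-dimensional Gibbs states\\ of Ising ferromagnets at all temperatures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Gibbs states of a ferromagnetic Ising model on $\Z^d$ whose correlation functions vary in a single direction $\omega$. For the nearest-neighbour model, at every temperature below the critical one, we prove that each such state is a mixture of the plus state, the minus state and \emph{layers}. These are extremal states that are stochastically monotone across one flat interface. For all couplings with a finite first moment, we then show that the layers with a given rational normal are totally ordered, and that those with an irrational normal are described by one monotone family, which is unique up to a shift.

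The classification of the states invariant under $d$ independent translations is due to Bodineau and Raoufi. Our results cover the states invariant under $d-1$ translations, and their quasi-periodic analogues, without any low temperature assumption.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and description of the model}

\noindent
This paper deals with the equilibrium states of a ferromagnet in which the two phases coexist along a flat interface. In a deterministic model of phase coexistence, the profile across the interface is typically monotone, and two profiles are compared by sliding one over the other. We ask whether the same holds for Gibbs states at an arbitrary temperature, where the interface has overhangs and is surrounded by thermal fluctuations of large density. We prove that it does.

\medskip

The model is the following. Let $d\ge2$ and let $J:\Z^d\to[0,+\infty)$ be a coupling function, in which the inverse temperature is absorbed. We assume that
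\begin{equation}\label{J1}\tag{J1}
J(0)=0\quad\mbox{and}\quad J(z)=J(-z)\quad\mbox{for all }z\in\Z^d,
\end{equation}
that nearest neighbours interact,
\begin{equation}\label{J2}\tag{J2}
J(z)>0\quad\mbox{if }|z|=1,
\end{equation}
and that a flat interface has finite energy per unit area,
\begin{equation}\label{J3}\tag{J3}
\sum_{z\in\Z^d}|z|\,J(z)<+\infty.
\end{equation}
Thus $J$ may be anisotropic and of infinite range. The choice $J(z)=\beta|z|^{-\alpha}$ is allowed for $\alpha>d+1$. In one of the results we specialize to the nearest-neighbour model
\begin{equation}\label{NN}\tag{J3$'$}
J(z)=\beta\ \mbox{ if }|z|=1,\qquad J(z)=0\ \mbox{ otherwise}.
\end{equation}

For a finite set $\Lambda\subset\Z^d$ and $\xi\in\{-1,1\}^{\Z^d}$, let $\gamma^\xi_\Lambda$ be the probability measure on the configurations equal to $\xi$ outside $\Lambda$ given by
$$
\gamma_\Lambda^\xi(\sigma)\ \propto\ \exp\Big(\sum_{\{x,y\}\cap\Lambda\ne\varnothing}J(x-y)\,\sigma_x\sigma_y\Big).
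$$
A \emph{Gibbs state} is a probability measure $\mu$ such that $\mu=\int\gamma^\xi_\Lambda\,d\mu(\xi)$ for every finite $\Lambda$. We set $m_\mu(x):=\mu(\sigma_x)$. Translations act by $(\theta_k\sigma)_x:=\sigma_{x+k}$, and $\theta_k\mu$ is the image of $\mu$. We write $\mu\preceq\mu'$ if $\mu(f)\le\mu'(f)$ for all non-decreasing local functions $f$. Two states are \emph{comparable} if $\mu\preceq\mu'$ or $\mu'\preceq\mu$. There are a largest and a smallest Gibbs state, $\mu^+$ and $\mu^-$, with constant magnetizations $\pm m^*$. We always suppose that
\begin{equation}\label{M}\tag{M}
m^*>0,
\end{equation}
since otherwise there is only one Gibbs state.

\smallskip

A description of all Gibbs states is available for the planar nearest-neighbour model, where they are the mixtures of $\mu^+$ and $\mu^-$, by the theorem of Aizenman and Higuchi~\cite{A80,H81}. For $d\ge3$ this fails: Dobrushin~\cite{D72} constructed states with a rigid horizontal interface at low temperature, and van Beijeren~\cite{vB75} obtained them below the critical temperature of the model on $\Z^{d-1}$. The classification problem in these dimensions is open; see~\cite{DS85}.

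It is natural to organize the problem by the number of translation symmetries of the state. The case of $d$ symmetries was settled at all temperatures by Bodineau~\cite{B06} and, for general couplings, by Raoufi~\cite{R20}: only the mixtures of $\mu^+$ and $\mu^-$ occur. The case of $d-1$ symmetries is the first in which interfaces appear. Here one would like to know whether a state can contain several interfaces, whether its pure components keep the symmetries along the interface, and how two pure states with parallel interfaces are related. At low temperature, interface states can be analyzed by contour expansions~\cite{D72,DS85,HKZ88}. To our knowledge, these questions have not been answered outside the perturbative regime.

Answers are known in two simpler settings. For periodic variational problems, the ordering of plane-like minimizers goes back to Moser and Bangert~\cite{M86,B89}. For random height functions with convex interactions, where the interface is a graph and there is no bulk, the relations between ergodic Gibbs measures of equal slope were found by Sheffield~\cite[Chapter~8]{S05}.

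\smallskip

Our proof follows the scheme of~\cite{S05}. We exchange two independent samples on their infinite disagreement clusters, show that the result is again an equilibrium measure, and apply the argument of Burton and Keane~\cite{BK89,GKN92}. The clusters are those of the two-replica representation of Chayes, Machta and Redner~\cite{CMR98}; see~\cite{vdB93} for disagreement percolation and~\cite{EHL26} for a recent use of cluster swapping in spin models. For height functions, the middle step follows from the variational principle for the specific free energy. That principle does not see an Ising interface, which occupies no volume. We replace it with an estimate of surface order. This rests on a correlation inequality showing that the infinite clusters stay close to the interface, even though the two samples disagree on a positive fraction of the whole lattice.

\section{Main results}

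\noindent
Fix a unit vector $\omega\in\R^d$. We call it \emph{rational} if it is proportional to an integer vector, and \emph{irrational} otherwise. We set
$$
Z_\omega:=\{k\in\Z^d:k\cdot\omega=0\},\qquad G:=\overline{\{k\cdot\omega:k\in\Z^d\}}.
$$
If $\omega$ is rational, $G$ is a discrete subgroup of $\R$ and we give it the counting measure. Otherwise $G=\R$, with the Lebesgue measure. Integrals in $t$ and the expression ``a.e.\ $t$'' refer to this measure. In the rational case, ``a.e.'' therefore means ``every''.

\begin{definition}
A \emph{layer} with normal $\omega$ is an extremal Gibbs state $\nu$ such that
$$
\nu\preceq\theta_k\nu\quad\mbox{whenever }k\cdot\omega\ge0,\qquad\mbox{and}\qquad\lim_{x\cdot\omega\to\pm\infty}m_\nu(x)=\pm m^*.
$$
\end{definition}

A layer is invariant under $Z_\omega$, as one sees by using both $k$ and $-k$. Our first result describes the set of all layers with a given normal.

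\begin{mainthm}\label{thm1}
Assume \eqref{J1}, \eqref{J2}, \eqref{J3} and \eqref{M}.
\begin{enumerate}[(i)]
\item If $\omega$ is rational, any two layers with normal $\omega$ are comparable.
\item Let $\omega$ be irrational and suppose that a layer with normal $\omega$ exists. Then there is a strictly increasing, left-continuous family $(\nu_t)_{t\in\R}$ of Gibbs states, with $\theta_k\nu_t=\nu_{t+k\cdot\omega}$, such that every layer $\nu$ with normal $\omega$ satisfies
\begin{equation}\label{sandwich}
\nu_t\preceq\nu\preceq\nu_{t+}
\end{equation}
for exactly one $t$. Here $\nu_{t+}$ is the weak limit from the right. For all but countably many $t$, we have $\nu_t=\nu_{t+}$ and this state is a layer.
\item If in \textup{(ii)} the group $Z_\omega$ has rank at most one, then $t\mapsto\nu_t$ is a continuous bijection of $\R$ onto the set of layers with normal $\omega$.
\end{enumerate}
\end{mainthm}

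The rank condition in (iii) holds for almost every direction, and for every irrational direction when $d=3$.

We now drop extremality, monotonicity and the conditions at infinity. What remains is the requirement that correlations depend on the position $x$ only through $x\cdot\omega$.

\begin{definition}
A \emph{one-dimensional family} in the direction $\omega$ is a measurable family $(\mu_t)_{t\in G}$ of Gibbs states such that
\begin{equation}\label{cov}
\theta_k\mu_t=\mu_{t+k\cdot\omega}\quad\mbox{for all }t\in G\mbox{ and }k\in\Z^d.
\end{equation}
Its \emph{profile} is the function $M(t):=\mu_t(\sigma_0)$, so that $m_{\mu_t}(x)=M(t+x\cdot\omega)$.
\end{definition}

For rational $\omega$, this is the same as a single $Z_\omega$-invariant Gibbs state together with its translates.

\begin{mainthm}\label{thm2}
Let $d\ge3$ and assume \eqref{NN}, with $\beta$ larger than the critical value $\beta_c$. Let $(\mu_t)$ be a one-dimensional family in the direction $\omega$. Then, for a.e.\ $t$, the state $\mu_t$ is a mixture of $\mu^+$, $\mu^-$ and layers with normal $\omega$ or $-\omega$.

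In particular, every Gibbs state invariant under $d-1$ linearly independent translations is a mixture of $\mu^+$, $\mu^-$ and layers whose normal is orthogonal to these translations.
\end{mainthm}

\begin{remark}
Take $\omega=e_d$. By Theorems~\ref{thm1} and~\ref{thm2}, at every subcritical temperature a Gibbs state that is ergodic under horizontal translations is extremal. It is either one of $\mu^\pm$ or has a single monotone interface, and the states with the plus phase on top form a chain. Moreover, each of them is invariant under every lattice rotation or reflection $g$ fixing $e_d$. Indeed, $g\nu$ is comparable with $\nu$, and $g$ has finite order.
\end{remark}

\begin{remark}
We make no claim about the existence of layers, which is the question of roughening. For rational $\omega$, we do not claim that the chain in Theorem~\ref{thm1}(i) consists of the lattice translates of one state.
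\end{remark}

Both theorems follow from a comparison principle. Given $\varepsilon_-,\varepsilon_+\in\{-1,1\}$, we say that a one-dimensional family has \emph{type} $(\varepsilon_-,\varepsilon_+)$ if its profile satisfies
\begin{equation}\label{type}
\lim_{R\to+\infty}\frac1R\int_0^R\Big(|M(t)-\varepsilon_+m^*|+|M(-t)-\varepsilon_-m^*|\Big)\,dt=0.
\end{equation}
We denote by $\rho_\mu$ the probability measure on extremal states in the decomposition $\mu=\int\nu\,d\rho_\mu(\nu)$.

\begin{mainthm}\label{thm3}
Assume \eqref{J1}, \eqref{J2}, \eqref{J3} and \eqref{M}. Let $(\mu_t)$ and $(\mu_t')$ be one-dimensional families with the same direction and the same type. Then, for a.e.\ $t$, the states $\nu$ and $\nu'$ are comparable for $\rho_{\mu_t}\otimes\rho_{\mu'_t}$-almost every pair $(\nu,\nu')$.
\end{mainthm}

No rate is required in \eqref{type}, so the interfaces are not assumed to have finite mean width.

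\smallskip

Section~\ref{secdouble} recalls some facts on Gibbs states and introduces the two-replica representation. Section~\ref{secaux} contains the estimates of surface order. Theorem~\ref{thm3} is proved in Section~\ref{sec3}, and Theorems~\ref{thm1} and~\ref{thm2} are deduced from it in Sections~\ref{sec1} and~\ref{sec2}.

\section{Gibbs states and disagreement clusters}\label{secdouble}

\subsection{Basic facts}

We use the following standard results; see~\cite[Chapter~7]{G11} and~\cite[Chapters~3 and~6]{FV17}.

\begin{enumerate}[(a)]
\item If $\xi\le\xi'$, then $\gamma_\Lambda^\xi\preceq\gamma_\Lambda^{\xi'}$. The set of Gibbs states and the relation $\preceq$ are closed under weak limits.
\item If $\mu\preceq\mu'$, there is a coupling with $\sigma\le\sigma'$. Hence the bounded functional
$$
F(\mu):=\sum_{x\in\Z^d}2^{-|x|}\,m_\mu(x)
$$
is strictly increasing with respect to $\preceq$.
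\item Conditioning a Gibbs state on a tail event gives a Gibbs state. The extremal states are the tail trivial ones, and two distinct extremal states are mutually singular. The product of two extremal states is tail trivial.
\item The measure $\rho_\mu$ is unique. If $\Lambda^{(n)}$ are finite sets increasing to $\Z^d$, then for $\mu$-a.e.\ $\sigma$ the measures $\gamma^\sigma_{\Lambda^{(n)}}$ converge weakly to an extremal state $\nu^\sigma$, whose law is $\rho_\mu$.
\end{enumerate}

We write $\Lambda_R:=[-R,R]^d\cap\Z^d$. A slab of bounded width contains at most $CR^{d-1}$ points of $\Lambda_R$. Conversely, for large $R$, a slab $\{|x\cdot\omega-u|\le d\}$ contains at least $cR^{d-1}$ lattice points of any ball of radius $R$ whose centre is within $9R/10$ of its middle plane.

A measurable function on $G$ that is invariant under all the shifts $t\mapsto t+k\cdot\omega$ is a.e.\ constant. In particular, an invariant property that holds for a.e.\ $t\in[-d,d]$ holds for a.e.\ $t$.

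\subsection{The doubled system}

An \emph{edge} is a pair $\{x,y\}$ with $J(x-y)>0$. Given two spin configurations $\sigma,\sigma'$, set
$$
\tau:=\frac{\sigma-\sigma'}2,\qquad q:=\frac{\sigma+\sigma'}2.
$$
Independently, declare each edge with $\tau_x=\tau_y\ne0$ \emph{open} with probability $1-e^{-4J(x-y)}$. All other edges are closed. Almost surely, each site belongs to finitely many open edges. We write $X$ for the triple formed by $\sigma$, $\sigma'$ and the set of open edges. Its law, when $(\sigma,\sigma')$ has law $\mu\otimes\mu'$, is denoted by $P^{\mu,\mu'}$.

For a finite set $Q$, let $\Gamma_Q$ be the kernel that resamples the spins in $Q$ from $\gamma_Q^\sigma\otimes\gamma_Q^{\sigma'}$ and then resamples the edges meeting $Q$ by the rule above. A \emph{doubled state} is a law of $X$ that is invariant under every $\Gamma_Q$. It is enough to check this for $Q=\Lambda_K$, $K\ge1$. If $\mu,\mu'$ are Gibbs states, $P^{\mu,\mu'}$ is a doubled state.

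A \emph{cluster} is a connected component of $\{\tau\ne0\}$ for the open edges. The function $\tau$ is constant on it, and this value is its \emph{sign}. We denote by $\I^\pm$ the union of the infinite clusters of sign $\pm1$, and we set $\I:=\I^+\cup\I^-$.

To \emph{flip} a cluster is to exchange $\sigma$ and $\sigma'$ on it. This preserves $q$ and changes the sign of $\tau$ there. We have
$$
\sigma_x\sigma_y+\sigma'_x\sigma'_y=2q_xq_y+2\tau_x\tau_y.
$$
So, in the joint weight of spins and edges, an edge with both ends in $\{\tau\ne0\}$ contributes $e^{2J}-e^{-2J}$ if it is open and $e^{-2J}$ if it is closed, whatever the signs. An edge with exactly one end in $\{\tau\neq0\}$ contributes $1$. Therefore
\begin{equation}\label{flip}
\mbox{flipping a finite cluster does not change the weight of a configuration.}
\end{equation}
It follows that flipping all the finite clusters that meet a given finite set preserves every doubled state. To see this, decompose according to the union $Q$ of these clusters and use the invariance under $\Gamma_Q$.

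We also need a local modification. For a cube $Q$, let $\mathcal M_QX$ be obtained from $X$ as follows. Put $\tau=1$ on $Q$ and open the nearest-neighbour edges inside $Q$. Keep the open edges joining $Q$ to outside sites with $\tau=1$, and close all other edges meeting $Q$. By \eqref{J2} and the summability of $J$, the configuration $\mathcal M_QX$ is an atom of $\Gamma_Q(X,\cdot)$. Hence, for a doubled state $P$ and any event $\mathcal N$,
\begin{equation}\label{modify}
P(\mathcal N)=0\quad\mbox{implies}\quad P(\mathcal M_QX\in\mathcal N)=0.
\end{equation}
The same holds with the two signs exchanged.

\subsection{Infinite clusters and stochastic order}

\begin{lemma}\label{order}
Let $\nu,\nu'$ be extremal Gibbs states. If $P^{\nu,\nu'}(\I^+\ne\varnothing,\ \I^-\ne\varnothing)=0$, then $\nu$ and $\nu'$ are comparable.
\end{lemma}

\begin{proof}
The event $\{\I^-\ne\varnothing\}$ is unaffected by the deletion of finitely many sites. By Kolmogorov's law, its conditional probability given the spins is $0$ or $1$, and it is a tail function of $(\sigma,\sigma')$. By (c), the event has probability $0$ or $1$. The same is true for $\I^+$, so we may assume that $\I^-=\varnothing$ almost surely.

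Let $f$ be a non-decreasing function of the spins in a finite set $S$. Flip the finite clusters meeting $S$, and call $\hat\sigma$ the new first configuration. Its law is $\nu$. On $S$, it equals $\sigma'$ outside $\I^+$ and equals $1$ on $\I^+$. Hence $f(\hat\sigma)\ge f(\sigma')$, and $\nu(f)\ge\nu'(f)$.
\end{proof}

The next inequality keeps the infinite clusters out of the bulk.

\begin{lemma}\label{density}
For any Gibbs states $\mu,\mu'$ and any $x\in\Z^d$,
$$
P^{\mu,\mu'}(x\in\I)\le m^*-\frac{|m_\mu(x)+m_{\mu'}(x)|}2.
$$
\end{lemma}

\begin{proof}
Let $\Lambda\ni x$ be finite. Let $H(\sigma,\sigma')$ be the conditional probability, given the spins, that $x$ is joined to $\Z^d\setminus\Lambda$ by an open path on which $\tau=1$. This is a non-decreasing function of the set $\{\sigma=1,\sigma'=-1\}$. So $H$ is non-decreasing in $\sigma$ and non-increasing in $\sigma'$. Since $\mu\preceq\gamma_\Lambda^+$,
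$$
P^{\mu,\mu'}(x\in\I^+)\le(\gamma_\Lambda^+\otimes\mu')(H).
$$
Under $\gamma_\Lambda^+\otimes\mu'$ we have $\tau\ge0$ outside $\Lambda$, so every cluster leaving $\Lambda$ has sign $1$. By \eqref{flip}, the clusters contained in $\Lambda$ do not contribute to the mean of $\tau_x$. The right-hand side above is thus equal to this mean. Letting $\Lambda\uparrow\Z^d$, and then repeating the argument with $\mu\otimes\gamma_\Lambda^-$, we find
$$
2P^{\mu,\mu'}(x\in\I^+)\le\min\{m^*-m_{\mu'}(x),\ m^*+m_\mu(x)\}.
$$
The same bound holds for $\I^-$, with $\mu$ and $\mu'$ exchanged. Adding the two proves the lemma.
\end{proof}

\section{Auxiliary results}\label{secaux}

\noindent
Throughout this section, $(P_t)_{t\in G}$ is a measurable family of doubled states such that
\begin{equation}\label{thin}
\theta_kP_t=P_{t+k\cdot\omega}\qquad\mbox{and}\qquad\lim_{R\to+\infty}\frac1R\int_{-R}^RP_t(0\in\I)\,dt=0.
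\end{equation}
We write $E_t$ for the expectation under $P_t$ and $I:=G\cap[-2d,2d]$. For every non-negative function $g$ on $G$,
\begin{equation}\label{slide}
\int_Ig(t+x\cdot\omega)\,dt\ge\int_{-d}^dg(t)\,dt\qquad\mbox{if }x\in\Z^d\mbox{ and }|x\cdot\omega|\le d.
\end{equation}

\subsection{A boundary estimate}

For $x\in\Lambda_R$, put $h_x:=\sum_{y\notin\Lambda_R}J(x-y)$. Then
$$
h_x\le T(R-|x|_\infty),\qquad\mbox{where }T(n):=\sum_{|z|_\infty>n}J(z).
$$
By \eqref{J3}, we have $\sum_{n\ge0}T(n)<+\infty$. In particular,
\begin{equation}\label{hsum}
\sum_{x\in\Lambda_R}h_x\le CR^{d-1}.
\end{equation}
Let $\partial_R$ be the set of sites of $\I\cap\Lambda_R$ that belong to an open edge leaving $\Lambda_R$, and let
$$
Y_R:=|\partial_R|+\sum_{x\in\I\cap\Lambda_R}h_x.
$$

\begin{lemma}\label{boundary}
There is a sequence of integers $R\to+\infty$ along which $R^{1-d}E_tY_R\to0$, both in $L^1(I)$ and for a.e.\ $t\in I$.
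\end{lemma}

\begin{proof}
Let $u(x)$ be the average over $t\in I$ of $P_t(x\in\I)=P_{t+x\cdot\omega}(0\in\I)$. By \eqref{thin},
$$
\sum_{x\in\Lambda_R}u(x)\le CR^{d-1}\int_{-CR}^{CR}P_t(0\in\I)\,dt=o(R^d).
$$
The site $x$ has an open edge leaving $\Lambda_R$ with probability at most $4h_x$. Since $u$ and $h$ are bounded,
$$
\int_IE_tY_R\,dt\le C\sum_{x\in\Lambda_R}\min\{u(x),T(R-|x|_\infty)\}.
$$
The function $\varphi(a):=\sum_{n\ge0}\min\{a,T(n)\}$ is concave and tends to $0$ as $a\to0$. Summing over $R$ and using Jensen's inequality, we get
$$
\sum_{R=n}^{2n}\int_IE_tY_R\,dt\le C\sum_{x\in\Lambda_{2n}}\varphi(u(x))\le C|\Lambda_{2n}|\,\varphi\Big(\frac1{|\Lambda_{2n}|}\sum_{x\in\Lambda_{2n}}u(x)\Big)=o(n^d).
$$
We choose the best $R\in[n,2n]$ for each $n$ and pass to a subsequence.
\end{proof}

In the rest of the section, $R$ tends to infinity along this sequence.

\subsection{The number of infinite clusters}

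The following is the argument of Burton and Keane, applied to cubes placed along a hyperplane.

\begin{proposition}\label{finite}
For a.e.\ $t$, there are $P_t$-almost surely at most two infinite clusters of each sign.
\end{proposition}

\begin{proof}
Call a cube a \emph{trifurcation} if its sites are connected by open edges inside it, and its deletion leaves at least three infinite components of its cluster. Fix $K\ge1$ and let $g(t)$ be the $P_t$-probability that $\Lambda_K$ is a trifurcation. Choose $N\ge cR^{d-1}$ sites $x_i$ with $|x_i\cdot\omega|\le d$ such that the cubes $x_i+\Lambda_K$ are disjoint and contained in $\Lambda_R$.

We claim that at most $2|\partial_R|$ of these cubes are trifurcations. At most $|\partial_R|$ of them meet $\partial_R$. Consider the graph of the open edges inside $\Lambda_R$, and contract each of the chosen cubes that is a trifurcation to a vertex. A trifurcation not meeting $\partial_R$ separates from one another three points of $\partial_R$ in its component. Take a spanning forest of the graph, and repeatedly delete the vertices of degree at most one that contain no point of $\partial_R$. The remaining forest has at most $|\partial_R|$ leaves, and the trifurcations in question have degree at least three in it. So there are at most $|\partial_R|$ of them, and the claim follows.

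Taking expectations and using \eqref{slide} and Lemma~\ref{boundary}, we obtain
$$
N\int_{-d}^dg(t)\,dt\le2\int_IE_tY_R\,dt=o(N).
$$
Thus, for a.e.\ $t\in[-d,d]$, almost surely no cube $\Lambda_K$ is a trifurcation. If three infinite clusters of sign $1$ meet $\Lambda_K$, then $\Lambda_K$ is a trifurcation of $\mathcal M_{\Lambda_K}X$. By \eqref{modify}, this has probability zero for every $K$. The other sign is treated in the same way. The conclusion is translation invariant, so it holds for a.e.\ $t\in G$.
\end{proof}

\subsection{Flipping the infinite clusters}

Let $\Phi X$ be the configuration obtained from $X$ by flipping all the infinite clusters of sign $-1$. Let $\widetilde P_t$ be the law of $\Phi X$ under $P_t$. The next result is the main step of the paper.

\begin{proposition}\label{swap}
For a.e.\ $t$, the measure $\widetilde P_t$ is a doubled state.
\end{proposition}

\begin{proof}
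Fix integers $K\le r$ and set $Q:=\Lambda_K$. Let $f$ be the indicator of an event depending on the spins and the edges contained in $\Lambda_r$, and let
$$
g(t):=\widetilde P_t(f-\Gamma_Qf).
$$
There are countably many choices of $K$, $r$ and $f$, and $\Phi$ commutes with translations. It therefore suffices to prove that $g=0$ a.e.\ in $[-d,d]$.

\smallskip

\emph{Step 1: localization.} Let $\delta\in(0,1/10)$ and choose $L>r$ such that
\begin{equation}\label{L}
\sum_{x\in Q}\ \sum_{y\notin\Lambda_L}J(x-y)\le\delta.
\end{equation}
Define $\Gamma_Q'$ like $\Gamma_Q$, but ignoring the couplings in \eqref{L} when the spins are sampled. Removing any subset of these couplings changes the probabilities of the spins in $Q$ by factors between $e^{-4\delta}$ and $e^{4\delta}$. It thus changes the mean of $f$ by at most $5\delta$. The function $f':=f-\Gamma'_Qf$ depends only on the spins and edges in $\Lambda_L$, and
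\begin{equation}\label{fprime}
|f'-(f-\Gamma_Qf)|\le5\delta.
\end{equation}

Choose $N\ge c_LR^{d-1}$ sites $x_i$ with $|x_i\cdot\omega|\le d$ such that the cubes $x_i+\Lambda_L$ are disjoint and contained in $\Lambda_R$. Fix $t\in I$ for which $R^{1-d}E_tY_R\to0$. Let $s_i$ be the sign of $g(t+x_i\cdot\omega)$, and set
$$
\mathcal E:=\Big\{\frac1N\sum_{i=1}^Ns_i\,f'\circ\theta_{x_i}\ge5\delta+2\sqrt\delta\Big\}.
$$
This event depends only on the spins and edges contained in $\Lambda_R$. We denote this part of $X$ by $Z$.

\smallskip

\emph{Step 2: the event $\mathcal E$ is rare in equilibrium.} We claim that
\begin{equation}\label{rare}
\Gamma_{\Lambda_R}(X,\mathcal E)\le e^{-4\delta N}\quad\mbox{for every }X.
\end{equation}
Let $U$ be the union of the cubes $x_i+Q$. Since $\Gamma_{\Lambda_R}=\Gamma_{\Lambda_R}\Gamma_U$, it is enough to prove the bound for $\Gamma_U$. When sampling the spins in $U$, delete the couplings between different cubes. By \eqref{L}, the original law is at most $e^{4\delta N}$ times the new one. Under the new law the variables $f'\circ\theta_{x_i}$ are independent. Each of them ranges in an interval of length one, and has mean at most $5\delta$ in absolute value. By Hoeffding's inequality, the new probability of $\mathcal E$ is at most $e^{-8\delta N}$. This proves \eqref{rare}.

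\smallskip

\emph{Step 3: the event $\mathcal E$ is rare after the flip.} For $S\subset\Lambda_R$, let $\Phi_SZ$ be obtained by flipping the clusters of $Z$ that meet $S$. Here clusters are computed with the edges inside $\Lambda_R$ only. The map $\Phi_S$ is an involution. By the computation leading to \eqref{flip}, it preserves the weights of the edges inside $\Lambda_R$. For fixed outside spins, it changes the remaining part of the exponent,
$$
\sum_{x\in\Lambda_R}\ \sum_{y\notin\Lambda_R}2J(x-y)\,(q_xq_y+\tau_x\tau_y),
$$
by at most $4\sum h_x$, the sum being over the flipped sites.

Let $\kappa\in(0,1)$. Let $\mathcal Z_S$ be the set of $Z$ for which $\Phi_SZ\in\mathcal E$ and the sum of $h_x$ over the flipped sites is at most $\kappa N$. Conditioning on the outside spins and using \eqref{rare}, we get
\begin{equation}\label{ZS}
P_t(Z\in\mathcal Z_S)\le e^{4\kappa N-4\delta N}.
\end{equation}

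Suppose now that $\Phi X\in\mathcal E$ and $Y_R\le\kappa N$, and take $S:=\partial_R\cap\I^-$. Every site of $\I^-\cap\Lambda_R$ is joined to $S$ inside $\Lambda_R$, so $\Phi$ acts on $Z$ as $\Phi_S$ does. Hence $Z\in\mathcal Z_S$ and $|S|\le\kappa N$. Moreover, each $x\in S$ has an open edge leaving $\Lambda_R$. For a fixed set $S$, given $Z$ and all the spins, these last events are independent and have probabilities at most $4h_x$. A union bound over $S$ and \eqref{ZS} give
\begin{align*}
P_t\big(\Phi X\in\mathcal E,\ Y_R\le\kappa N\big)
&\le e^{4\kappa N-4\delta N}\sum_{|S|\le\kappa N}\ \prod_{x\in S}4h_x\\
&\le e^{4\kappa N-4\delta N}\,\kappa^{-\kappa N}\prod_{x\in\Lambda_R}(1+4\kappa h_x).
\end{align*}
By \eqref{hsum}, the last product is at most $e^{C_L\kappa N}$. So the right-hand side tends to zero if $\kappa$ is small enough, depending on $\delta$ and $L$. Also, $P_t(Y_R>\kappa N)\to0$ by the choice of $t$. Therefore $\widetilde P_t(\mathcal E)\to0$.

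\smallskip

\emph{Step 4: conclusion.} As $|f'|\le1$, Step~3 and \eqref{fprime} imply that
$$
\limsup_{R\to+\infty}\frac1N\sum_{i=1}^N|g(t+x_i\cdot\omega)|\le10\delta+2\sqrt\delta\quad\mbox{for a.e. }t\in I.
$$
We integrate over $I$. By Fatou's lemma, which applies since $|g|\le1$, and by \eqref{slide},
$$
\int_{-d}^d|g(t)|\,dt\le|I|\,\big(10\delta+2\sqrt\delta\big).
$$
Since $\delta$ is arbitrary, the proof is complete.
\end{proof}

\section{Proof of Theorem~\ref{thm3}}\label{sec3}

\noindent
\emph{Step 1.} Let $\mathcal C:=\{\I^+\ne\varnothing,\ \I^-\ne\varnothing\}$. This event is translation invariant, so $P^{\mu_t,\mu_t'}(\mathcal C)$ equals a constant $w$ for all $t$ in an invariant set $G_0$ of full measure. Since
$$
P^{\mu_t,\mu_t'}=\iint P^{\nu,\nu'}\,d\rho_{\mu_t}(\nu)\,d\rho_{\mu'_t}(\nu'),
$$
Lemma~\ref{order} reduces the theorem to the statement $w=0$. We suppose that $w>0$.

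\smallskip

\emph{Step 2.} Define $P_t:=P^{\mu_t,\mu_t'}(\,\cdot\mid\mathcal C)$ for $t\in G_0$, and $P_t:=P^{\mu_t,\mu_t'}$ otherwise. The event $\mathcal C$ is unaffected by the deletion of finitely many sites, so each $P_t$ is a doubled state. Let $M$ and $M'$ be the two profiles. By Lemma~\ref{density},
$$
w\,P_t(0\in\I)\le m^*-\frac{|M(t)+M'(t)|}2\le\frac{|M(t)-\varepsilon m^*|+|M'(t)-\varepsilon m^*|}2
$$
for either sign $\varepsilon$. The two families have the same type, so \eqref{thin} holds.

\smallskip

\emph{Step 3.} Fix $t\in G_0$ for which Propositions~\ref{finite} and~\ref{swap} both apply. Under $P_t$, the number of infinite clusters is almost surely between two and four. The map $\Phi$ does not change the edges. Thus $\widetilde P_t$ is a doubled state under which there are almost surely between two and four infinite clusters, all of sign $1$.

For some $K$, the cube $\Lambda_K$ meets all of them with positive probability. On this event, each infinite component left by the deletion of $\Lambda_K$ is attached to $\Lambda_K$ by an open edge. Hence $\mathcal M_{\Lambda_K}X$ has exactly one infinite cluster. This contradicts \eqref{modify}, and so $w=0$. \qed

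\medskip

By comparing a family with its own translates, we obtain the monotonicity of its components.

\begin{proposition}\label{components}
Assume \eqref{J1}, \eqref{J2}, \eqref{J3} and \eqref{M}. Let $(\mu_t)$ be a one-dimensional family of type $(\varepsilon_-,\varepsilon_+)$. For a.e.\ $t$ the following holds. If $\varepsilon_-=\varepsilon_+=\pm1$, then $\mu_t=\mu^\pm$. Otherwise, $\rho_{\mu_t}$-almost every $\nu$ is a layer with normal $\varepsilon_+\omega$.
\end{proposition}

\begin{proof}
Write $\rho_t:=\rho_{\mu_t}$. For each $k\in\Z^d$, apply Theorem~\ref{thm3} with $\mu'_t:=\theta_k\mu_t$. Comparability is a closed relation. So, for a.e.\ $t$, each element of the support of $\rho_t$ is comparable with each element of its image under $\theta_k$. In particular, $\rho_t$-a.e.\ $\nu$ is comparable with all its translates.

Let $k\cdot\omega=0$. Then $\theta_k$ preserves both $\rho_t$ and the set $\{\nu:\nu\preceq\theta_k\nu\}$. On this set, $F(\theta_k\nu)-F(\nu)$ is non-negative and has zero integral, so $\theta_k\nu=\nu$ a.e.\ by (b). The set $\{\nu:\theta_k\nu\preceq\nu\}$ is treated likewise. Hence a.e.\ $\nu$ is invariant under $Z_\omega$.

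Let $k\cdot\omega>0$. For $\rho_t$-a.e.\ $\nu$, the sequence $n\mapsto m_\nu(nk)$ is monotone on $\Z$. Call $\ell_\pm(\nu)$ its limits at $\pm\infty$. Then
$$
\int\ell_\pm\,d\rho_t=\lim_{n\to\pm\infty}M(t+nk\cdot\omega).
$$
By \eqref{type}, the Ces\`aro means of the sequence on the right converge to $\varepsilon_\pm m^*$ in $L^1_{\rm loc}(G)$. So the limit equals $\varepsilon_\pm m^*$ for a.e.\ $t$. Since $|\ell_\pm|\le m^*$, it follows that $\ell_\pm(\nu)=\varepsilon_\pm m^*$ for $\rho_t$-a.e.\ $\nu$.

If $\varepsilon_-=\varepsilon_+=\pm1$, the monotone sequence is constant, and $M=\pm m^*$ a.e. For a.e.\ $t$ we then have $m_{\mu_t}\equiv\pm m^*$, and $\mu_t=\mu^\pm$ by (b).

If $\varepsilon_\pm=\pm1$, the relation $\theta_k\nu\preceq\nu$ is impossible, so $\nu\preceq\theta_k\nu$. This holds for all $k$ with $k\cdot\omega\ge0$. Thus $m_\nu(x)$ is a non-decreasing function of $x\cdot\omega$, with limits $\pm m^*$, and $\nu$ is a layer with normal $\omega$. The last case follows by replacing $\omega$ with $-\omega$.
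\end{proof}

\section{Proof of Theorem~\ref{thm1}}\label{sec1}

\subsection{Rational normals}

Let $\nu$ be a layer. The state $\theta_k\nu$ depends only on $t=k\cdot\omega$, and these states form a one-dimensional family of type $(-1,1)$. They are extremal, and the point $t=0$ has positive measure in $G$. Statement (i) is therefore a special case of Theorem~\ref{thm3}.

\subsection{Irrational normals}

Fix a layer $\bar\nu$. Since $\theta_k\bar\nu$ is a non-decreasing function of $k\cdot\omega$, we may define
$$
\nu_t:=\lim_{k\cdot\omega\uparrow t,\ k\cdot\omega<t}\theta_k\bar\nu\qquad\mbox{for }t\in\R.
$$
By (a), this is a non-decreasing, left-continuous one-dimensional family, with $\nu_0\preceq\bar\nu\preceq\nu_{0+}$. Its profile $M$ tends to $\pm m^*$ at $\pm\infty$. So it has type $(-1,1)$, and $\nu_t\to\mu^\pm$ as $t\to\pm\infty$.

The family is strictly increasing. Indeed, if $\nu_t=\nu_u$ with $t<u$, choose $k$ with $0<k\cdot\omega<u-t$. Then $\theta_k\nu_t=\nu_t$, which contradicts the limits of $M$. Since $F(\nu_t)$ is monotone, there are at most countably many $t$ with $\nu_t\ne\nu_{t+}$.

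Let $t$ be a point of continuity and let $k\cdot\omega<t<k'\cdot\omega$. Then $\theta_k\bar\nu\preceq\nu_t\preceq\theta_{k'}\bar\nu$, and the two outer states are extremal. Applying (a) and (d) to monotone couplings, we see that almost every extremal component of $\nu_t$ lies between them. We let $k\cdot\omega$ and $k'\cdot\omega$ tend to $t$, and conclude that almost every component equals $\nu_t$. Hence $\nu_t$ is extremal, and it is a layer.

Now let $\nu$ be any layer with normal $\omega$, and let $(\nu'_t)$ be the family built from it in the same way. For each $a\in\R$, Theorem~\ref{thm3} shows that $\nu'_t$ and $\nu_{t+a}$ are comparable for a.e.\ $t$. By Fubini's theorem, $\nu_t'$ and $\nu_u$ are comparable for a.e.\ $(t,u)$. By left-continuity, they are comparable for all $(t,u)$. Since $\nu_0'\ne\mu^\pm$, the number
$$
t_0:=\sup\{u:\nu_u\preceq\nu'_0\}
$$
is finite, and $\nu_{t_0}\preceq\nu_0'\preceq\nu_{t_0+}$. Translating the second relation by $k$ and letting $k\cdot\omega\downarrow0$, we obtain $\nu'_{0+}\preceq\nu_{t_0+}$. As $\nu_0'\preceq\nu\preceq\nu'_{0+}$, this gives \eqref{sandwich} with $t=t_0$. The value $t_0$ is unique by strict monotonicity, and (ii) is proved.

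\subsection{Continuity}

To obtain (iii), it remains to show that $\nu_t=\nu_{t+}$ for every $t$. Couple these two states so that $\sigma\le\sigma'$. The mean $u(y)$ of $\sigma'_y-\sigma_y$ is the jump of $M$ at $t+y\cdot\omega$. It is constant on the cosets of $Z_\omega$, and its sum over the cosets is at most $2$. For a finite set $\Lambda$, put
$$
D_\Lambda:=\sum_{y\notin\Lambda}(\sigma'_y-\sigma_y)\sum_{x\in\Lambda}J(x-y).
$$
We claim that the mean of $D_\Lambda$ is bounded along some sequence increasing to $\Z^d$. If $Z_\omega=\{0\}$, this is clear because $u$ is summable. If $Z_\omega=\Z k_0$, we take
$$
\Lambda^{(n)}:=\{x\in\Z^d:|x\cdot k_0|\le n,\ \operatorname{dist}(x,\R k_0)\le H_n\}.
$$
Consider first the sites $y$ with $|y\cdot k_0|>n$. Along each coset, their distance from the slab $\{|x\cdot k_0|\le n\}$ grows linearly. So they contribute at most $C\sum_jT(j)$ in total. The other sites outside $\Lambda^{(n)}$ contribute at most $Cn$ times the sum of $u$ over the cosets at distance larger than $H_n$ from $\R k_0$. This is at most $1$ if $H_n$ increases fast enough. The claim follows.

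By Fatou's lemma, $D:=\liminf_nD_{\Lambda^{(n)}}$ is almost surely finite. On events depending on the spins in $\Lambda$, we have $\gamma_\Lambda^{\sigma}\le e^{2D_\Lambda}\gamma_\Lambda^{\sigma'}$. By (d), it follows that $\nu^\sigma\le e^{2D}\nu^{\sigma'}$. Distinct extremal states are singular, so $\nu^\sigma=\nu^{\sigma'}$ almost surely. Taking expectations gives $\nu_t=\nu_{t+}$. This completes the proof of Theorem~\ref{thm1}. \qed

\section{Proof of Theorem~\ref{thm2}}\label{sec2}

\noindent
In view of Proposition~\ref{components}, we have to decompose an arbitrary one-dimensional family into families that have a type. Throughout the section, $d\ge3$ and \eqref{NN} holds with $\beta>\beta_c$.

\subsection{A bound on the number of mixed cubes}

We use the following theorem of Pisztora~\cite[Theorem~1.2]{P96}. It applies for all $\beta>\beta_c$, with the single density $m^*$, by the results of Bodineau~\cite{B05,B06}.

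\begin{proposition}[\cite{P96,B05,B06}]\label{pisztora}
For every $\eta>0$ there are $l,\ell_0,c>0$ with the following property. Consider the random-cluster measure with cluster weight $2$ and edge parameter $1-e^{-2\beta}$ in a cube of side $\ell\ge\ell_0$, with arbitrary boundary conditions. With probability at least $1-e^{-c\ell^{d-1}}$, the largest cluster in the cube has volume within $\eta\ell^d$ of $m^*\ell^d$, and the other clusters of diameter larger than $l$ have total volume at most $\eta\ell^d$.
\end{proposition}

Write $\sigma(Q)$ for the average of the spins in a cube $Q$. We say that $Q$ is \emph{$\delta$-bad} if $\big||\sigma(Q)|-m^*\big|>\delta$.

\begin{lemma}\label{mixed}
For every $\delta>0$ there are $c,C,\ell_0>0$ with the following property. If $\mu$ is a Gibbs state and $Q_i\subset\Lambda_R$ are disjoint cubes of sides $\ell_i\ge\ell_0$, then
$$
\sum_i\ell_i^{d-1}\,\mu(Q_i\mbox{ is $\delta$-bad})\le CR^{d-1}+C\sum_ie^{-c\ell_i^{d-1}}.
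$$
\end{lemma}

\begin{proof}
Let $\gamma^0$ be the Ising measure in $\Lambda_R$ with free boundary conditions. It is obtained by giving independent uniform signs to the clusters of the random-cluster model. We apply Proposition~\ref{pisztora} with $\eta=\delta/4$.

Suppose that $Q_i$ is $\delta$-bad and $\ell_0$ is large. The clusters of diameter at most $l$ that touch the boundary of $Q_i$ cover at most $\eta\ell_i^d$ sites. So one of two things happens. Either the event of Proposition~\ref{pisztora} fails in $Q_i$, or the spins of the interior clusters of diameter at most $l$ have a sum larger than $\eta\ell_i^d$ in absolute value.

Given the edges, the events of the second kind are independent, and have probabilities at most $2e^{-c\ell_i^d}$ by Hoeffding's inequality. The bound for the events of the first kind holds conditionally on the edges not contained in $Q_i$. Hence, with a new constant $c$,
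$$
\gamma^0(Q_i\mbox{ is $\delta$-bad for all }i\in S)\le\prod_{i\in S}e^{-2c\ell_i^{d-1}}
$$
for every set $S$ of indices. Let $W$ be the sum of $\ell_i^{d-1}$ over the $\delta$-bad cubes. Expanding the product that defines $e^{cW}$, we find
$$
\gamma^0(e^{cW})\le\prod_i\big(1+e^{-c\ell_i^{d-1}}\big).
$$
The marginal of $\mu$ on $\Lambda_R$ is at most $e^{CR^{d-1}}\gamma^0$. The lemma follows from Jensen's inequality.
\end{proof}

\subsection{The phases at infinity}

Let $A:=100d$, $\ell_j:=2^j$ and $Q_j(x):=x+\{0,\dots,\ell_j-1\}^d$. Fix $\delta\in(0,m^*/4)$ and set
$$
p_j(t):=\mu_t\big(Q_j(0)\mbox{ is $\delta$-bad}\big).
$$
The constants below may depend on $\delta$. We first prove that
\begin{equation}\label{summable}
\sum_j\frac1{\ell_j}\int_{A\ell_j/3}^{5A\ell_j/3}p_j(t)\,dt<+\infty.
\end{equation}

Let $j_0$ be large, fix $n>j_0$, and let $R$ be much larger than $A\ell_n$. For each $j\in[j_0,n]$, choose a residue class modulo $\ell_j\Z^d$. Consider the cubes $Q_j(x)$ with $x$ in this class and in
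$$
S_j:=\{x\in\Lambda_R:A\ell_j/4\le x\cdot\omega\le7A\ell_j/4\}.
$$
For each $j$ there are at most $CR^{d-1}$ of them. They lie in $\Lambda_{2R}$ and in the slab $\{A\ell_j/8<y\cdot\omega<2A\ell_j\}$. So the cubes whose indices $j$ are congruent modulo $4$ are disjoint. We apply Lemma~\ref{mixed} to each of the four collections, and average over the residue classes. This gives
$$
\sum_{j=j_0}^n\frac1{\ell_j}\sum_{x\in S_j}p_j(t+x\cdot\omega)\le CR^{d-1},
$$
with $C$ independent of $n$. We now integrate over $t\in[-d,d]$. Each $u\in[A\ell_j/3,5A\ell_j/3]$ is within $d$ of $x\cdot\omega$ for at least $cR^{d-1}$ sites $x\in S_j$. Dividing by $R^{d-1}$ and letting $n\to+\infty$, we obtain \eqref{summable}.

Next, let $B_j$ be the set of lattice points in the ball of centre $A\ell_j\omega$ and radius $A\ell_j/2$. Let $\mathcal B_j$ be the event that $Q_j(x)$ is $2\delta$-bad for some $x\in B_j$. For such an $x$, all the cubes $Q_j(x+z)$ with $|z|_\infty\le\delta\ell_j/(2d)$ are $\delta$-bad, and there are at least $c\ell_j^d$ of them. By Markov's inequality,
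$$
\int_{-d}^d\mu_t(\mathcal B_j)\,dt\le\frac C{\ell_j}\int_{A\ell_j/3}^{5A\ell_j/3}p_j(t)\,dt.
$$
By \eqref{summable} and the Borel--Cantelli lemma, for a.e.\ $t\in[-d,d]$ only finitely many of the events $\mathcal B_j$ occur, $\mu_t$-almost surely.

If $\mathcal B_j$ does not occur, then $|\sigma(Q_j(x))|>m^*/2$ on $B_j$. This average changes by at most $2/\ell_j$ between neighbouring sites, so for large $j$ it has a constant sign on $B_j$. The signs for $j$ and $j+1$ agree. Indeed, if $x$ is a lattice point nearest to $\frac54A\ell_j\omega$, then $x\in B_{j+1}$, and $Q_{j+1}(x)$ is a union of $2^d$ cubes $Q_j(y)$ with $y\in B_j$.

We let $\delta\to0$ along a sequence and repeat the argument for $-\omega$. For a.e.\ $t\in[-d,d]$ and $\mu_t$-a.e.\ $\sigma$, we find signs $\varepsilon_\pm(\sigma)$ such that
\begin{equation}\label{limits}
\lim_{j\to+\infty}\ \max_{x\in\pm B_j}\big|\sigma(Q_j(x))-\varepsilon_\pm(\sigma)\,m^*\big|=0.
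\end{equation}

\subsection{Conclusion}

Let $x_j$ be a lattice point nearest to $A\ell_j\omega$. For $\varepsilon=(\varepsilon_-,\varepsilon_+)$, define
$$
\mathcal T_\varepsilon:=\Big\{\liminf_{j\to+\infty}\varepsilon_+\,\sigma(Q_j(x_j))>0\ \mbox{ and }\ \liminf_{j\to+\infty}\varepsilon_-\,\sigma(Q_j(-x_j))>0\Big\}.
$$
These four events are disjoint, translation invariant and belong to the tail $\sigma$-algebra. So $\mu_t(\mathcal T_\varepsilon)$ is a.e.\ equal to a constant $w_\varepsilon$. By \eqref{limits}, the four constants add up to one.

Suppose that $w_\varepsilon>0$. Set $\mu^\varepsilon_t:=\mu_t(\,\cdot\mid\mathcal T_\varepsilon)$ when $\mu_t(\mathcal T_\varepsilon)=w_\varepsilon$, and $\mu_t^\varepsilon:=\mu^+$ on the remaining invariant null set. By (c), this is a one-dimensional family. Let $M^\varepsilon$ be its profile, and let $v:=m^*-\varepsilon_+M^\varepsilon\ge0$. By \eqref{limits} and dominated convergence,
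$$
\frac1{\ell_j^{2d}}\int_{-d}^d\ \sum_{x\in B_j}\ \sum_{y\in Q_j(x)}v(t+y\cdot\omega)\,dt\longrightarrow0.
$$
Each site $y$ within $0.45\,A\ell_j$ of $A\ell_j\omega$ appears $\ell_j^d$ times in this sum. Counting these sites in slabs, we deduce that
$$
\frac1{\ell_j}\int_{0.6\,A\ell_j}^{1.4\,A\ell_j}v(t)\,dt\longrightarrow0.
$$
These intervals cover a half-line, and the same argument applies in the direction $-\omega$. Thus $(\mu^\varepsilon_t)$ has type $\varepsilon$. Since $\mu_t=\sum_\varepsilon w_\varepsilon\mu_t^\varepsilon$ for a.e.\ $t$, the first assertion of Theorem~\ref{thm2} follows from Proposition~\ref{components}.

Finally, let $\mu$ be invariant under $d-1$ linearly independent translations, and let $\omega$ be a unit vector orthogonal to them. Then $\omega$ is rational, and these translations generate a subgroup of finite index in $Z_\omega$. The average $\bar\mu$ of the translates of $\mu$ over its cosets is invariant under $Z_\omega$. The first assertion therefore applies to $\bar\mu$. Since $\rho_\mu$ is absolutely continuous with respect to $\rho_{\bar\mu}$, it applies to $\mu$ as well. This completes the proof of Theorem~\ref{thm2}. \qed

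\end{document}
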